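\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hd}{\mathsf h}
\DeclareMathOperator{\Var}{Var}

\title[A short proof of the exact overlaps conjecture]{A short proof of the exact overlaps conjecture on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kittle and Kogler, and independently OpenAI, recently showed that the dimension of any self-similar measure on the line is given by the expected formula in the random walk entropy and the Lyapunov exponent. We give a short proof of this theorem. It is based on an inequality that bounds the entropy of a finitely supported random variable by counting the scales at which it is hard to estimate through Gaussian noise. Exact dimensionality is the only input from the dimension theory of self-similar measures.
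\end{abstract}

\maketitle

\section{Introduction}

The dimension of a self-similar measure is difficult to compute when its pieces overlap. This paper gives a short treatment of the problem on the line. Let $g_i(x)=r_ix+b_i$, for $1\le i\le k$, be distinct maps of $\R$ with $0<|r_i|<1$, and let $\mu=\sum_i p_i\delta_{g_i}$ be a probability measure with positive weights. The associated self-similar measure is the unique probability measure $\nu$ with $\nu=\sum_ip_i(g_i)_*\nu$ \cite{Hut}. By a theorem of Feng and Hu \cite[Theorem 2.8]{FH} it is exact dimensional: the ratio $\log\nu([x-r,x+r])/\log r$ converges as $r\to0$, for $\nu$-almost every $x$, to a constant $\dim\nu\in[0,1]$.

With $H$ denoting Shannon entropy, the Lyapunov exponent and the random walk entropy of $\mu$ are
\[
 \chi_\mu=\sum_ip_i\log|r_i|\qquad\text{and}\qquad h_\mu=\lim_{n\to\infty}\frac1nH(\mu^{*n}).
\]
The maps have exact overlaps if two different words in them give the same composition. The exact overlaps conjecture, which for sets goes back to Simon \cite{S}, says that nothing else can push the dimension below its natural upper bound. Its general form \cite[Conjecture 3]{VS} expresses $\dim\nu$ through $h_\mu$ and $\chi_\mu$.

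Hochman \cite{H} proved the conjecture for exponentially separated systems. Later results include those of Varj\'u \cite{V} on Bernoulli convolutions, of Rapaport \cite{R22} on algebraic contraction ratios, and of Rapaport and Varj\'u \cite{RV} on systems of three maps. The general case was settled in 2026 by Kittle and Kogler \cite{KK} and by OpenAI \cite{OAI}. We give a new proof of their theorem.

\begin{theorem}\label{thm:main}
For every finitely supported probability measure $\mu$ on the contracting similarities of $\R$, the associated self-similar measure $\nu$ has
\[
 \dim\nu=\min\left\{1,\frac{h_\mu}{|\chi_\mu|}\right\}.
\]
\end{theorem}

The ratios may be unequal or negative, and exact overlaps are allowed. The statement for sets follows in the usual way.

\begin{corollary}\label{cor:sets}
Suppose that $g_1,\dots,g_k$ have no exact overlaps, and define $s\ge0$ by $\sum_i|r_i|^s=1$. Then their attractor has Hausdorff dimension $\min\{1,s\}$.
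\end{corollary}

The proofs in \cite{KK} and \cite{OAI} both have two stages. The first is an inequality for the entropy lost when independent variables are added. It is proved with Poisson partitions in \cite[Theorem 1.3]{KK} and with randomly perturbed nested partitions in \cite[Lemma 3.2]{OAI}. The second stage accumulates contributions from disjoint blocks of the random walk, of rapidly increasing lengths. In \cite{KK} this is done by variance summation, and Hochman's theorem is also used. Rapaport \cite{R26} simplified the argument of \cite{OAI} for homogeneous systems while extending it to diagonal self-affine ones, and kept both stages. According to \cite{KK}, the supplement to that paper, which we have not consulted, contains a further proof through the same inequality.

The proof below uses neither stage, nor Hochman's theorem. Its outside inputs are exact dimensionality, the Berry--Esseen theorem and standard information theory, including the formula for the derivative of mutual information in a Gaussian channel. It is given in full in Sections~\ref{sec:ineq} and~\ref{sec:main}.

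\subsection*{An entropy inequality}

Throughout, logarithms are natural, $I$ is mutual information, $\hd$ is differential entropy, and $N$ is a standard Gaussian independent of all other variables. For a bounded real random variable $X$ and $t\in\R$, put
\[
 F_X(t)=I(X;e^tX+N)=\hd(e^tX+N)-\hd(N).
\]
This is a smooth version of the entropy of $X$ at scale $e^{-t}$, and its slope lies in $[0,1]$. We call a bounded random variable $Z$ \emph{$(\beta,a_0)$-unsaturated} if
\begin{equation}\label{eq:unsat}
 F_Z(t)-F_Z(t-a)\le\beta a\qquad\text{for all $t\in\R$ and $a\ge a_0$.}
\end{equation}

\begin{theorem}\label{thm:ineq}
For all $\beta\in(0,1)$ and $a_0>0$ there is an integer $q\ge2$ with the following property. Let $Z$ be $(\beta,a_0)$-unsaturated, let $X$ be a finitely supported real random variable independent of $Z$, and let $S_m$ denote a sum of $m$ independent copies of $X$. Then
\begin{equation}\label{eq:ineq}
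 H(X)\le\frac4{1-\beta}\sum_{j=1}^\infty2^{-j}\min\bigl\{q^j\,I(X;X+Z),\ H(S_{q^j})\bigr\}.
\end{equation}
\end{theorem}

So if adding $Z$ hides $X$ well, and the entropy of sums of copies of $X$ grows slowly, then $X$ has little entropy. The distances between the atoms of $X$ play no role.

\subsection*{Deduction of Theorem~\ref{thm:main} from Theorem~\ref{thm:ineq}}

Here is the argument when all ratios equal $\lambda\in(0,1)$ and $\dim\nu<1$. A sample of $\nu$ has the form $B_n+\lambda^nZ'$, where $B_n$ is the sum of the first $n$ terms of the random series and $Z'\sim\nu$ is independent of $B_n$. Self-similarity shows that $Z'$ is unsaturated. It also shows that the sample carries exactly $n|\chi_\mu|\dim\nu$ units of information about $B_n$.

Up to $o(n)$, all of this information is accounted for by the interval of length $\lambda^n$ containing $B_n$. Let $X$ be $B_n$ conditioned on that interval. Then $I(X;X+\lambda^nZ')=o(n)$ on average, while counting digits gives $H(S_m)\le nk\log(m+1)$. Divide \eqref{eq:ineq} by $n$. The first bound makes every term tend to zero, and the second dominates the $j$th term by $O(j2^{-j})$. Thus $H(X)=o(n)$ on average, which means that $h_\mu=|\chi_\mu|\dim\nu$.

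\subsection*{Relation to earlier arguments}

Several ingredients are borrowed. From \cite{KK} and \cite{OAI} we take the idea of conditioning on a coarse interval and exploiting the small sumsets of $B_n$. As in those papers, unequal ratios are handled by conditioning on the ratios of blocks, a device of Galicer, Saglietti, Shmerkin and Yavicoli \cite{GSSY}. Uniform non-saturation appears in \cite[Lemma 13]{BV} and in \cite{OAI}.

Applying the Berry--Esseen theorem to many copies of $X$, and returning to one copy by the Kaimanovich--Vershik inequality \cite{KV}, is the mechanism of Hochman's inverse theorem \cite{H}. Gaussian smoothing was used for self-similar measures by Kittle \cite{Kit}. The interpretation of $F_X'$ as a dimension is due to Wu and Verd\'u \cite{WV}.

The new point is to count scales. The set of scales at which $F_X'$ exceeds $\varepsilon$ is controlled by a number of copies that is only polynomial in $1/\varepsilon$. This one estimate takes the place of both stages described above.

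\subsection*{Machine Contribution Statement}
The proof and the text were produced by an AI model. They have not been formally verified.

\section{Proof of Theorem~\ref{thm:ineq}: Counting scales}\label{sec:ineq}

For a bounded random variable $X$, define
\[
 v_X(t)=\E\bigl[\Var(e^tX\mid e^tX+N)\bigr].
\]
We will see that $H(X)=\int v_X$ when $X$ is finitely supported, so it suffices to bound the measure of the level sets of $v_X$. If $v_X(t)\ge\varepsilon$ and $m$ is a large power of $1/\varepsilon$, then $F_{S_m}$ has average slope close to $1$ on a window ending at $t$. On that window $F_Z$ has average slope at most $\beta$. Each such window therefore contributes to $I(S_m;S_m+Z)$, and this limits how many there can be.

We first collect standard facts. The notation $F_{X\mid Y}$ and $v_{X\mid Y}$ refers to the random functions attached to the conditional law of $X$ given $Y$.

\begin{lemma}\label{lem:basic}
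Let $X$ and $Z$ be bounded real random variables.
\begin{enumerate}
\item[(i)] We have $F_X(t)\le\frac12\log(1+e^{2t}\Var X)$, and $F_{cX+b}(t)=F_X(t+\log|c|)$ for $c\neq0$.
\item[(ii)] We have $F_X(t)=\int_{-\infty}^tv_X$ and $0\le v_X\le1$.
\item[(iii)] For any random vector $Y$ we have $v_X\ge\E[v_{X\mid Y}]$. If $X$ and $Z$ are independent, then $v_{X+Z}\ge\max\{v_X,v_Z\}$.
\item[(iv)] If $A$ takes finitely many values, then $I(A;e^tZ+N)$ is at most $I(A;Z)$ and tends to $I(A;Z)$ as $t\to\infty$.
\item[(v)] If $X$ is finitely supported and independent of $Z$, then
\[
 \int_\R(v_{X+Z}-v_Z)=I(X;X+Z).
\]
In particular, $\int_\R v_X=H(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The Gaussian maximizes differential entropy for a given variance. The second claim follows from the invariance of $\hd$ under translation and reflection, and the symmetry of $N$.

(ii) The I-MMSE formula of Guo, Shamai and Verd\'u \cite[Theorem 1]{GSV}, a form of de Bruijn's identity, states that whenever $\E[X^2]<\infty$,
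\[
 \frac{d}{ds}I(X;\sqrt s\,X+N)=\frac12\,\E\bigl[\Var(X\mid\sqrt s\,X+N)\bigr]\qquad(s>0).
\]
Taking $s=e^{2t}$ gives $F_X'=v_X$, and $F_X(t)\to0$ as $t\to-\infty$ by (i). Estimating $e^tX$ by the observation $e^tX+N$ itself has mean square error $1$, so $v_X\le1$.

(iii) Observing $Y$ as well can only reduce the mean square error. For the second claim, condition $X+Z$ on either summand.

(iv) We have $I(A;e^tZ+N)=I(A;Z+e^{-t}N)$. The upper bound is the data processing inequality. The limit follows because relative entropy, and hence mutual information, is lower semicontinuous under weak convergence \cite[Lemma 1.4.3]{DE}.

(v) By (ii) and independence,
\[
 \int_{-\infty}^t(v_{X+Z}-v_Z)=\hd\bigl(e^t(X+Z)+N\bigr)-\hd(e^tZ+N)=I\bigl(X;e^t(X+Z)+N\bigr).
\]
The integrand is non-negative by (iii). Let $t\to\infty$ and use (iv). The last claim is the case $Z=0$.
\end{proof}

The next lemma is the main step. We use the Berry--Esseen theorem in the following form \cite[XVI.5, Theorem 1]{Fel}. If $\Delta_1,\dots,\Delta_m$ are i.i.d.\ with mean zero and variance $\sigma^2>0$, then the distribution function of their sum differs from that of $\mathcal N(0,m\sigma^2)$ by at most $3\,\E|\Delta_1|^3/(\sigma^3\sqrt m)$ at every point.

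\begin{lemma}[Amplification]\label{lem:amp}
There is an absolute constant $C>0$ such that the following holds. Let $S$ be a sum of $m$ independent copies of a finitely supported variable $X$, and put $a=\frac12\log m$. Whenever $v_X(t)>0$,
\[
 F_S(t)-F_S(t-a)\ge a+\tfrac32\log v_X(t)-C.
\]
\end{lemma}

\begin{proof}
Replacing $X$ by $e^tX$, we may assume that $t=0$. Write $v=v_X(0)$. Take i.i.d.\ triples $(X_i,Y_i,X_i')$, $1\le i\le m$, as follows: $X_i$ is a copy of $X$, $Y_i$ is $X_i$ plus an independent standard Gaussian, and $X_i,X_i'$ are conditionally i.i.d.\ given $Y_i$. Put
\[
 Y=(Y_1,\dots,Y_m),\qquad S=\sum_iX_i,\qquad S'=\sum_iX_i'.
\]
Then $S$ and $S'$ are conditionally i.i.d.\ given $Y$. By Lemma~\ref{lem:basic}(ii) and (iii),
\begin{equation}\label{eq:condition}
 F_S(0)-F_S(-a)\ge\E[F_{S\mid Y}(0)]-\E[F_{S\mid Y}(-a)].
\end{equation}
Since $\E[\Var(S\mid Y)]=mv\le e^{2a}$, Lemma~\ref{lem:basic}(i) and Jensen's inequality show that $\E[F_{S\mid Y}(-a)]\le\frac12\log2$.

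It remains to bound $\E[F_{S\mid Y}(0)]$ from below. The differences $\Delta_i=X_i-X_i'$ are i.i.d.\ with mean zero and variance $2v$. Both $Y_i-X_i$ and $Y_i-X_i'$ are standard Gaussians, so $\E|\Delta_i|^3\le8\,\E|N|^3$ by Minkowski's inequality. As $v\le1$, the Berry--Esseen theorem gives
\begin{equation}\label{eq:anti}
 \sup_{x\in\R}\Prob\bigl[x<S-S'\le x+1\bigr]=O\bigl(m^{-1/2}v^{-3/2}\bigr)
\end{equation}
with an absolute implied constant.

Let $\varphi$ be the density of $N$. Given $Y$, the variable $S+N$ has density $f_Y(x)=\E[\varphi(x-S')\mid Y]$. By Jensen's inequality and the conditional independence of $S$ and $S'$,
\[
 \hd(S+N\mid Y)=-\E[\log f_Y(S+N)]\ge-\log\E[f_Y(S+N)]=-\log\E[\varphi(S-S'+N)].
\]
Because $\sum_{u\in\Z}\sup_{(u,u+1]}\varphi<\infty$, conditioning on $N$ and using \eqref{eq:anti} shows that the last expectation is $O(m^{-1/2}v^{-3/2})$. Hence
\[
 \E[F_{S\mid Y}(0)]=\hd(S+N\mid Y)-\hd(N)\ge a+\tfrac32\log v-O(1),
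\]
and the lemma follows from \eqref{eq:condition}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
With $C$ as in Lemma~\ref{lem:amp}, choose an integer $q\geq 2$ so large that
\[
 \tfrac12\log q\ge a_0\qquad\text{and}\qquad\tfrac{1-\beta}4\log q\ge\tfrac32\log2+C.
\]
Fix $j\ge1$ and set $m=q^j$, $a=\frac12\log m$ and $E_j=\{t:v_X(t)>2^{-j}\}$. Let $S=X_1+\dots+X_m$, where the $X_i$ are copies of $X$ independent of each other and of $Z$.

By Lemma~\ref{lem:basic}(iii), the function $\psi=v_{S+Z}-v_Z$ is non-negative and at least $v_S-v_Z$. For $t\in E_j$, Lemma~\ref{lem:amp} and \eqref{eq:unsat} therefore give
\[
 \int_{t-a}^t\psi\ge\bigl(a-\tfrac32j\log2-C\bigr)-\beta a\ge\frac{1-\beta}2\,a.
\]
The left side has integral $a\int_\R\psi$ over all $t\in\R$. So by Lemma~\ref{lem:basic}(v), the Lebesgue measure of $E_j$ satisfies
\begin{equation}\label{eq:count}
 |E_j|\le\frac2{1-\beta}\,I(S;S+Z).
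\end{equation}

We bound the right side in two ways. Trivially $I(S;S+Z)\le H(S)$. Also, the chain rule, independence and data processing give the Kaimanovich--Vershik bound
\begin{align*}
 I(S;S+Z)&\le\sum_{i=1}^mI(X_i;S+Z\mid X_1,\dots,X_{i-1})\\
 &=\sum_{i=1}^mI(X_i;X_i+\dots+X_m+Z)\le m\,I(X;X+Z).
\end{align*}

Finally, $0\le v_X\le1$ implies $v_X\le\sum_{j\ge1}2^{1-j}\mathbf 1_{E_j}$. Thus
\[
 H(X)=\int_\R v_X\le\sum_{j\ge1}2^{1-j}|E_j|,
\]
and inserting \eqref{eq:count} with the two bounds proves \eqref{eq:ineq}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Write $\alpha=\dim\nu$ and $\chi=|\chi_\mu|$. Implied constants may now depend on $\mu$. Let $\gamma_1,\gamma_2,\dots$ be independent with law $\mu$, and write
\[
 G_n=\gamma_1\circ\dots\circ\gamma_n,\qquad G_n(x)=R_nx+B_n.
\]
The limit $Z=\lim_nB_n$ is bounded and has law $\nu$. Moreover,
\begin{equation}\label{eq:split}
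 Z=B_n+R_nZ_n,\qquad\text{where $Z_n\sim\nu$ is independent of $(\gamma_1,\dots,\gamma_n)$.}
\end{equation}

We use three simple facts. First, $\log|R_n|$ is a sum of $n$ bounded i.i.d.\ variables of mean $-\chi$, so
\begin{equation}\label{eq:ratio}
 \E\bigl|\chi n+\log|R_n|\bigr|=O(\sqrt n).
\end{equation}
Second, a compactly supported exact dimensional measure has entropy dimension equal to its dimension \cite{FLR}, that is,
\begin{equation}\label{eq:entdim}
 H(\lfloor e^tZ\rfloor)=\alpha t+o(t)\qquad(t\to\infty).
\end{equation}
Third, every integer-valued random variable $U$ satisfies
\begin{equation}\label{eq:gibbs}
 H(U)\le2\,\E[\log(1+|U|)]+O(1).
\end{equation}
This is Gibbs' inequality for the probability weights proportional to $(1+|u|)^{-2}$.

In Section~\ref{sec:info} we show that $Z$ is unsaturated if $\alpha<1$, and that $Z$ reveals little about $G_n$ beyond the coarse position of $B_n$. Theorem~\ref{thm:ineq} is applied in Section~\ref{sec:conclusion}.

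\subsection{Information and dimension}\label{sec:info}

The identity in the next lemma is the dimension formula of Feng and Hu \cite{FH} for $\mu^{*n}$. We derive it by Gaussian smoothing, because the same calculation gives non-saturation. Wang and Tang \cite{WT} use Gaussian smoothing for a related inequality.

\begin{lemma}\label{lem:info}
For every $n\ge1$ we have $I(G_n;Z)=\alpha\chi n$. Moreover,
\[
 F_Z(t)-F_Z(t-a)\le\alpha a+O(\sqrt a)
\]
uniformly in $t\in\R$ and $a\ge1$.
\end{lemma}

\begin{proof}
Write $F=F_Z$, $A=\lfloor e^tZ\rfloor$ and $Y=e^tZ+N$. The chain rule gives
\[
 F(t)=H(A)-H(A\mid Y)+I(Z;Y\mid A).
\]
The last term is $O(1)$ by Lemma~\ref{lem:basic}(i), since $A$ confines $e^tZ$ to a unit interval. Also $H(A\mid Y)\le H(A-\lfloor Y\rfloor)=O(1)$ by \eqref{eq:gibbs}, since $|A-\lfloor Y\rfloor|\le1+|N|$. So $F(t)=\alpha t+o(t)$ as $t\to\infty$, by \eqref{eq:entdim}. It follows that for each $c>0$, as $\tau\to\infty$,
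\begin{equation}\label{eq:cesaro}
 \frac1\tau\int_0^\tau\bigl(F(t)-F(t-c)\bigr)\,dt=\frac1\tau\int_{\tau-c}^\tau F-\frac1\tau\int_{-c}^0F\longrightarrow\alpha c.
\end{equation}

By \eqref{eq:split} and Lemma~\ref{lem:basic}(i),
\begin{equation}\label{eq:identity}
 I(G_n;e^tZ+N)=\hd(Y)-\hd(Y\mid G_n)=F(t)-\E\bigl[F(t+\log|R_n|)\bigr].
\end{equation}
Average this over $t\in[0,\tau]$ and let $\tau\to\infty$. The left side tends to $I(G_n;Z)$ by Lemma~\ref{lem:basic}(iv). As $R_n$ takes finitely many values, \eqref{eq:cesaro} shows that the right side tends to $-\alpha\,\E[\log|R_n|]=\alpha\chi n$. This proves the first claim.

By Lemma~\ref{lem:basic}(iv), the quantity \eqref{eq:identity} is therefore at most $\alpha\chi n$ for every $t$. Since $F$ is $1$-Lipschitz,
\[
 F(t)-F(t-a)\le\alpha\chi n+\E\bigl|a+\log|R_n|\bigr|.
\]
Take $n=\lceil a/\chi\rceil$ and use \eqref{eq:ratio}.
\end{proof}

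Let $Q_n=\lfloor e^{\chi n}B_n\rfloor$ be the position of $B_n$ at the typical scale of $G_n$.

\begin{lemma}\label{lem:coarse}
We have $H(Q_n)=\alpha\chi n+o(n)$. There is also a sequence $\varepsilon_n\to0$ such that
\[
 I(G_n;Z\mid W)\le\varepsilon_nn
\]
for every function $W$ of $(\gamma_1,\dots,\gamma_n)$ that determines $Q_n$.
\end{lemma}

\begin{proof}
Let $U=Q_n-\lfloor e^{\chi n}Z\rfloor$. By \eqref{eq:split} we have $|U|\le1+O(e^{\chi n}|R_n|)$, so $H(U)=O(\sqrt n)$ by \eqref{eq:gibbs} and \eqref{eq:ratio}. The entropies of $Q_n$ and $\lfloor e^{\chi n}Z\rfloor$ differ by at most $H(U)$, so the first claim follows from \eqref{eq:entdim}. Also $H(Q_n\mid Z)\le H(U)$, whence $I(Q_n;Z)=\alpha\chi n+o(n)$.

By \eqref{eq:split}, $W$ and $Z$ are conditionally independent given $G_n$. The chain rule and Lemma~\ref{lem:info} then give
\[
 I(G_n;Z\mid W)=I(G_n;Z)-I(W;Z)\le\alpha\chi n-I(Q_n;Z)=o(n).\qedhere
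\]
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:info} gives $\alpha\chi n\le H(G_n)$, so $\alpha\le\min\{1,h_\mu/\chi\}$. It remains to prove that $h_\mu\le\alpha\chi$ when $\alpha<1$. In that case put $\beta=(1+\alpha)/2$. By Lemma~\ref{lem:info} there is $a_0$ such that $Z$ is $(\beta,a_0)$-unsaturated. By Lemma~\ref{lem:basic}(i), so is $cZ$ for every $c\ne0$. Let $q$ be given by Theorem~\ref{thm:ineq}.

Fix $\ell\ge1$ and let $n=L\ell$. Cut $\gamma_1,\dots,\gamma_n$ into $L$ consecutive blocks of length $\ell$, and write the composition of the $i$th block as $x\mapsto A_ix+D_i$. Then
\[
 R_n=A_1\cdots A_L,\qquad B_n=\sum_{i=1}^LA_1\cdots A_{i-1}D_i.
\]
All the $D_i$ lie in one set $\mathcal D$ with at most $k^\ell$ elements. Each $A_i$ is determined by the number of occurrences of each map in its block, so it takes at most $(\ell+1)^k$ values. With $W=(Q_n,A_1,\dots,A_L)$, Lemma~\ref{lem:coarse} gives
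\begin{equation}\label{eq:HW}
 H(W)\le\alpha\chi n+o(n)+n\,\frac{k\log(\ell+1)}\ell.
\end{equation}

Fix a value $w$ of $W$ with positive probability. On the event $W=w$, the ratio $R_n$ equals a constant $\rho\neq0$, so $G_n$ and $B_n$ determine each other. Let $X$ have the law of $B_n$ given $W=w$, and let $Z'\sim\nu$ be independent of $X$. By \eqref{eq:split},
\[
 H(X)=H(G_n\mid W=w),\qquad I(X;X+\rho Z')=I(G_n;Z\mid W=w).
\]
Every value of $X$ has the form $\sum_{i=1}^Lc_id_i$ with $d_i\in\mathcal D$, where the coefficients $c_i$ depend only on $w$. Hence a sum of $m$ copies of $X$ has the form $\sum_{i}\sum_{d\in\mathcal D}m_{i,d}\,c_id$ with integers $0\le m_{i,d}\le m$. It takes at most $(m+1)^{Lk^\ell}$ values, so
\[
 H(S_m)\le nk^\ell\log(m+1).
\]

Apply Theorem~\ref{thm:ineq} to $X$ and $\rho Z'$, and average over $w$. An average of minima is at most the minimum of the averages, so Lemma~\ref{lem:coarse} yields
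\[
 \frac{H(G_n\mid W)}n\le\frac4{1-\beta}\sum_{j=1}^\infty2^{-j}\min\bigl\{q^j\varepsilon_n,\ k^\ell\log(q^j+1)\bigr\}.
\]
Let $L\to\infty$ with $\ell$ fixed. Each term tends to zero, and $\sum_j2^{-j}\log(q^j+1)$ converges. By dominated convergence, $H(G_n\mid W)=o(n)$. Combining this with \eqref{eq:HW} and $H(G_n)\le H(W)+H(G_n\mid W)$, we obtain
\[
 h_\mu\le\alpha\chi+\frac{k\log(\ell+1)}\ell.
\]
Letting $\ell\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sets}]
Take $p_i=|r_i|^s$. In the absence of exact overlaps, $h_\mu=-\sum_ip_i\log p_i=s|\chi_\mu|$. By Theorem~\ref{thm:main}, the attractor supports a measure of dimension $\min\{1,s\}$. Covering the attractor by its images under the words of length $n$ gives the matching upper bound.
\end{proof}

\end{document}
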